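# Dispersive estimates for large magnetic potentials of critical decay in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\|e^{-itH}\|_{L^1\to L^\infty}\le C|t|^{-n/2}$ for $H=-(\nabla+iA)^2+V$ in every dimension $n\ge2$, when $A$ and $V\ge0$ obey the scale-invariant symbol bounds of $|x|^{-1}$ and $|x|^{-2}$. No smallness, homogeneity, gauge or spectral condition is imposed. The estimate follows from a pointwise description of the spectral measure, which also allows bound states and attractive singularities. We deduce decay and Strichartz estimates for the wave and Klein–Gordon equations. We also obtain Strichartz estimates, with no loss of angular derivatives, for the massless Dirac–Coulomb equation.

## 1. Introduction

Let $n\ge2$, $\Omega=\mathbb R^n\setminus\{0\}$ and
$$P=-\sum_{j=1}^n(\partial_j+iA_j)^2+V .$$
The coefficients are smooth on $\Omega$. They are real, or more generally Hermitian $d\times d$ matrices. We assume that for every multi-index $\beta$
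$$|\partial^\beta A(x)|\le M_\beta|x|^{-1-|\beta|},\qquad |\partial^\beta V(x)|\le M_\beta|x|^{-2-|\beta|},\tag{1}$$
with arbitrary constants $M_\beta$.

### Previous results

*Strichartz estimates.* D'Ancona and Fanelli [DF] treated the Schrödinger, wave, Klein–Gordon and Dirac equations with small magnetic potentials that decay faster than $|x|^{-1}$. For the Schrödinger equation with $|A|\lesssim\langle x\rangle^{-1-\varepsilon}$ and $n\ge3$, Erdoğan, Goldberg and Schlag [EGS] allowed large potentials. Endpoint estimates appear in [DFVV].

Critical electric potentials were treated in [BPST]. Large critical magnetic potentials have been treated when they are exactly homogeneous and satisfy $x\cdot A=0$. See [FFFP, FZZ, GYZZ] for $n=2$, and Jia and Zhang [JZ] for $n\ge3$. Jia and Zhang prove angularly localized pointwise bounds and leave the global bound open.

*The $L^1\to L^\infty$ estimate.* For decaying magnetic fields I know of global results in two settings.

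- Fanelli, Felli, Fontelos and Primo [FFFP] treat homogeneous potentials in the plane. See [DGZ] for the corresponding wave operators.
- Beceanu and Kwon [BK] treat $n=3$, with $A$ decaying roughly like $|x|^{-2}$ and with zero-energy assumptions on two operators.

To my knowledge the estimate was open for every nontrivial decaying field when $n\ge4$, and at critical decay when $n=3$. It was also open for smooth compactly supported fields in the plane, where weighted $L^2$ decay is known [Ko].

*The massless Dirac–Coulomb equation.* Strichartz estimates are known with a loss of angular derivatives [CSZ, Da].

### New results

Write $E_+=1_{(0,\infty)}(H)$.

**Theorem 1.** Assume (1) and one of the following.

- **(a)** $V\ge0$.
- **(b)** $n\ge3$, $A$ and $V$ are smooth on $\mathbb R^n$, $V\ge-C\langle x\rangle^{-2-\varepsilon}$ for some $C,\varepsilon>0$, and $Pu=0$ has no nonzero solution on $\mathbb R^n$ tending to $0$ at infinity.
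- **(c)** $A$ and $V$ are homogeneous of degrees $-1$ and $-2$, $x\cdot A=0$, and the angular part of $P$ is nonnegative.

Let $H$ be the Friedrichs extension of $P|_{C_c^\infty(\Omega)}$. Then
$$\|e^{-itH}E_+\|_{L^1\to L^\infty}\le C|t|^{-n/2}\qquad(t\neq0).$$
In cases (a) and (c), $E_+=I$.

For coefficients smooth on $\mathbb R^n$, $H$ is the usual operator with domain $H^2$. Case (a) includes every smooth compactly supported magnetic field, of any size and any total flux.

For $n\ge3$ the decay of $A$ cannot be weakened by any power, since Strichartz estimates can then fail [FG]. An attractive inverse-square potential destroys the estimate [FFFP]. Some smoothness is necessary when $n\ge4$ [GV]. We make no attempt to minimize it, so our class does not contain the rough potentials of [DF, EGS, BK].

Theorem 1 comes from a more general statement. Let $H$ be *any* self-adjoint extension of $P|_{C_c^\infty(\Omega)}$. Fix $0\le\sigma<n/2$ and put
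$$w(x)=\max(1,|x|^{-\sigma}),\qquad \kappa=\tfrac{n-1}2 .$$
Our only further hypothesis is the Bernstein inequality
$$|u(x)|\le M\lambda^{n/2}w(\lambda x)\|u\|_{L^2}\quad\text{for all }\lambda>0,\ u\in\operatorname{Ran}1_{[-\lambda^2,\lambda^2]}(H).\tag{$B_\sigma$}$$
Functions of $\sqrt H$ are understood to vanish on $\ker E_+$.

**Theorem 2.** Assume (1) and $(B_\sigma)$. The positive spectrum of $H$ is absolutely continuous. For every $k$ and all $x\ne y$ in $\Omega$, the kernel of the spectral density of $\sqrt H$ can be written as
$$e(\lambda;x,y)=\lambda^{n-1}\sum_{\rho\in\{|x-y|,\ |x|+|y|\}}\ \sum_\pm e^{\pm i\lambda\rho}\,a_{\rho,\pm}(\lambda;x,y),$$
where
$$|(\lambda\partial_\lambda)^la_{\rho,\pm}|\le C\,w(\lambda x)\,w(\lambda y)\,(1+\lambda\rho)^{-\kappa}\qquad(\lambda>0,\ l\le k).$$
The constant depends only on $k,n,d,\sigma,M$ and $(M_\beta)$.

**Theorem 3.** Assume (1) and $(B_\sigma)$.

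**(i)** The Schrödinger kernel satisfies
$$|e^{-itH}E_+(x,y)|\lesssim |t|^{-n/2}\,w(x/\sqrt{|t|})\,w(y/\sqrt{|t|}).$$

**(ii)** For $\varphi\in C_c^\infty((\frac12,2))$ and $\mu>0$,
$$|e^{-it\sqrt H}\varphi(\sqrt H/\mu)(x,y)|\lesssim\mu^n(1+\mu|t|)^{-\kappa}\,w(\mu x)w(\mu y),$$
$$|e^{-it\sqrt{1+H}}\varphi(\sqrt H/\mu)(x,y)|\lesssim\langle\mu\rangle^{\frac n2+1}|t|^{-n/2}\,w(\mu x)w(\mu y).$$

**(iii)** Let $2\le p,q<\infty$, $\sigma q<n$ and $f=E_+f$. If $\frac2p+\frac nq=\frac n2$, then
$$\|e^{-itH}f\|_{L^pL^q}\lesssim\|f\|_{L^2},\qquad \|e^{-it\sqrt{1+H}}f\|_{L^pL^q}\lesssim\big\|(1+H)^{\frac12(\frac12+\frac1p-\frac1q)}f\big\|_{L^2}.$$
If $\frac2p+\frac{n-1}q\le\frac{n-1}2$, then
$$\|e^{-it\sqrt H}f\|_{L^pL^q}\lesssim\big\|H^{\frac12(\frac n2-\frac nq-\frac1p)}f\big\|_{L^2}.$$

The endpoints $p=2$ are included. Section 8 verifies $(B_0)$ in the three cases of Theorem 1. It also verifies $(B_\sigma)$ with $\sigma<\frac{n-2}2$ whenever $V\ge-a|x|^{-2}$ and $0\le a<\frac{(n-2)^2}4$, so all Schrödinger admissible pairs are then allowed.

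**Corollary.** Assume (1) and $H\ge0$. Then $\|e^{-itH}\|_{1\to\infty}\lesssim|t|^{-n/2}$ for $t\neq0$ if and only if $\|e^{-tH}\|_{1\to\infty}\lesssim t^{-n/2}$ for $t>0$.

Finally, let $\alpha_0,\dots,\alpha_3$ be the Dirac matrices, with $\alpha_0$ the mass matrix. Let $W$ be a Hermitian $4\times4$ potential on $\mathbb R^3\setminus\{0\}$ satisfying
$$|\partial^\beta W|\le C_\beta|x|^{-1-|\beta|},\qquad \nu:=\sup|x|\,|W(x)|<1 .$$
By Nenciu [Ne], $-i\alpha\cdot\nabla+W$ has a unique self-adjoint extension $\mathcal D$ with domain contained in $H^{1/2}$. Put $\sigma_*=\nu$ in general, and $\sigma_*=1-\sqrt{1-\nu^2}$ for the Coulomb potential $W=\pm\nu/|x|$.

**Theorem 4.** Let $2\le p,q<\infty$, $\sigma_*q<3$ and $\frac1p+\frac1q\le\frac12$. Then
$$\|e^{-it\mathcal D}f\|_{L^pL^q}\lesssim\big\||\mathcal D|^{\frac32-\frac3q-\frac1p}f\big\|_{L^2}.$$
If $W$ anticommutes with $\alpha_0$, as magnetic potentials do, then $e^{-it(\mathcal D+\alpha_0)}$ satisfies the Klein–Gordon estimates of Theorem 3(iii), with $H=\mathcal D^2$ and $\sigma_*q<3$.

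In the Coulomb case the restriction on $q$ matches the singularity $|x|^{-\sigma_*}$ of the generalized eigenfunctions [CSZ].

### Method

The hypotheses are dilation invariant. It therefore suffices to work at frequency one, provided all bounds are uniform over the class.

We construct the wave emitted from $y$ by Hadamard's method, and cut it off before it reaches the shadow of the origin. The logarithmically large integral of $A$ along a ray enters only through a unitary factor, so it does no harm. The cutoff error is outgoing. Pairing it with the wave from $x$ gives an explicit Fresnel integral and a remainder controlled by Mourre theory.

The splitting into an explicit integral and an outgoing–incoming remainder is modelled on the study of scattering amplitudes by Isozaki–Kitada and Yafaev [IK, Ya]. Here it is carried out for point sources, uniformly in their positions.

## 2. Preliminaries

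Fix $n,d,\sigma,M,(M_\beta)$, and let $\mathcal H$ be the set of all operators satisfying (1) and $(B_\sigma)$ with these constants. **All bounds in Sections 2–7 are uniform over $\mathcal H$.** We write $\|\cdot\|$ for the $L^2$ norm and $B_r=\{|x|<r\}$.

Let $D_\mu f(x)=\mu^{n/2}f(\mu x)$. The map $H\mapsto H_\mu=\mu^{-2}D_\mu^{-1}HD_\mu$ preserves $\mathcal H$.

Each $H$ acts as $P$ in $\Omega$, so interior elliptic estimates apply there. In particular, $(B_\sigma)$ is automatic for $|x|\ge1/\lambda$. Every function in the Sobolev space $H^2$ that vanishes near $0$ belongs to $D(H)$. Consequently, multiplication by a cutoff equal to $1$ near $0$ preserves $D(H^m)$.

**Lemma 2.1.** Fix an integer $m>n/4$. For $x\in\Omega$ there are compactly supported matrix functions $k_{x,0},\dots,k_{x,m}\in L^2$ such that
$$u(x)=\sum_{j\le m}\int k_{x,j}^*\,H^ju\qquad(u\in D(H^m)).$$
If $|x|<3$, they can be chosen to vanish outside $B_4$, with $\|k_{x,j}\|\lesssim w(x)$.

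*Proof.* Summing $(B_\sigma)$ over dyadic spectral pieces gives $|u(x)|\lesssim w(x)(\|u\|+\|H^mu\|)$. Apply this to $\chi u$, where $\chi\in C_c^\infty(B_4)$ equals $1$ on $B_3$. Estimating $[P^m,\chi]u$ by elliptic regularity, we get
$$|u(x)|\lesssim w(x)\sum_{j\le m}\|H^ju\|_{L^2(B_4)}\qquad(|x|<3).\tag{2}$$
For $|x|\ge3$, elliptic regularity gives the same bound with $B(x,1)$ in place of $B_4$. Now use the Riesz representation theorem. ∎

The next lemma is a Rellich-type theorem; compare [IU]. We give a proof, by Kato's method, that covers systems.

**Lemma 2.2.** Assume (1). If $E>0$ and $u\in L^2$ solves $Pu=Eu$ in $\Omega$, then $u=0$.

*Proof.* Parallel transport along rays from the unit sphere gives a unitary change of gauge that removes the radial component of $A$. Then $v(r)=r^\kappa u(r\,\cdot)\in L^2(S^{n-1})$ satisfies
$$v''+Ev=L(r)v,\qquad L(r)=r^{-2}\nabla_r^*\nabla_r+V+\kappa(\kappa-1)r^{-2},$$
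where $\nabla_r$ is the covariant gradient on the sphere.

In this gauge, $\partial_r\nabla_r$ is multiplication by $r$ times a component of the curvature, so it is $O(r^{-1})$. Also $\partial_rV$ is a covariant derivative, so it is $O(r^{-3})$. By Cauchy–Schwarz,
$$rL'+\theta L\le Cr^{-2}\quad\text{as forms, for }\theta=1\text{ and }\theta=\tfrac32.\tag{3}$$

Put $\mathcal E_0=\|v'\|^2+E\|v\|^2-(Lv,v)$. By (3),
$$(r\mathcal E_0)'\ge(E-Cr^{-2})\|v\|^2\ge0$$
for large $r$. By elliptic regularity $\mathcal E_0$ is integrable at infinity. Hence $\mathcal E_0\le0$ for large $r$.

Next let $p=br^{-2/3}$ with $b>0$, let $f=e^{3br^{1/3}}v$, and put
$$\mathcal E=\|f'\|^2+\big(E+p^2-p'-\sqrt E/r\big)\|f\|^2-(Lf,f).$$
We have $f''-2pf'+(E+p^2-p'-L)f=0$. Using (3) and $2\sqrt E\|f'\|\|f\|\le\|f'\|^2+E\|f\|^2$, we obtain
$$r\mathcal E'+\tfrac32\mathcal E\ge\Big(\frac E2+\frac{b^2}{6r^{4/3}}-\frac b{9r^{5/3}}-\frac{\sqrt E}{2r}-\frac C{r^2}\Big)\|f\|^2.\tag{4}$$
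Moreover,
$$e^{-6br^{1/3}}\mathcal E=\mathcal E_0+p\,(\|v\|^2)'+\big(2p^2-p'-\sqrt E/r\big)\|v\|^2.\tag{5}$$

Suppose that $v(r_1)\ne0$ for some $r_1>0$. For $b$ large, (5) gives $\mathcal E(r_1)>0$, and the right side of (4) is nonnegative on $[r_1,\infty)$. Thus $\mathcal E>0$ on $[r_1,\infty)$.

For large $r$, the first and last terms on the right of (5) are nonpositive. So $(\|v\|^2)'>0$ for large $r$, which contradicts $u\in L^2$. ∎

**Lemma 2.3.** For intervals $I\subset[\frac1{10},10]$,
$$\sup_{H\in\mathcal H}\|\langle x\rangle^{-1}1_I(H)\|\to0\quad\text{as }|I|\to0.$$

*Proof.* Otherwise there are $H_j\in\mathcal H$, intervals $I_j$ shrinking to a point $E>0$, and unit vectors $u_j\in\operatorname{Ran}1_{I_j}(H_j)$ with $\|\langle x\rangle^{-1}u_j\|\ge c>0$.

Along a subsequence, the coefficients and the $u_j$ converge in $C^\infty(\Omega)$. The limit of the $u_j$ is an $L^2$ solution of the limiting equation, so it vanishes by Lemma 2.2. By $(B_\sigma)$ we have $|u_j|\lesssim w\in L^2_{\rm loc}(\mathbb R^n)$. Hence $u_j\to0$ in $L^2_{\rm loc}(\mathbb R^n)$, a contradiction. ∎

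## 3. A uniform outgoing–incoming estimate

Fix $r_0\ge1$. Let $X=\eta(|x|)x$, where $\eta$ is smooth, vanishes on $[0,r_0]$ and equals $1$ on $[2r_0,\infty)$. Let
$$\Lambda=-i\big(X\cdot\nabla+\tfrac12\operatorname{div}X\big)$$
be the self-adjoint generator of the unitary group induced by the flow of $X$.

The flow fixes $B_{r_0}$, so $e^{is\Lambda}$ preserves $D(H)$. For $|s|\le1$, the difference $e^{-is\Lambda}He^{is\Lambda}-H$ is a second-order differential operator. Its coefficients vanish on $B_{r_0}$ and, by (1), are bounded together with all their $s$-derivatives.

Thus $e^{-is\Lambda}He^{is\Lambda}$ is a smooth function of $s$ with values in the bounded operators $D(H)\to L^2$, with uniform bounds. By the Helffer–Sjöstrand formula, all commutators $\operatorname{ad}_\Lambda^N g(H)$ are bounded when $g$ is a symbol of negative order. For $g\in C_c^\infty$ the same formula gives
$$\|\operatorname{ad}_\Lambda^N(e^{-itH}g(H))\|\lesssim\langle t\rangle^{N+2}.\tag{6}$$

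Outside $B_{2r_0}$, the operator $i[H,\Lambda]-2H$ has order one and coefficients $O(|x|^{-1})$. Therefore
$$\|\langle x\rangle(i[H,\Lambda]-2H)u\|\lesssim\|u\|+\|Hu\|.$$
By Lemma 2.3, there is a uniform $\delta_0>0$ such that
$$1_I(H)\,i[H,\Lambda]\,1_I(H)\ge\tfrac1{10}1_I(H)\qquad\big(I\subset[\tfrac1{10},10],\ |I|\le\delta_0\big).$$

We use the following theorem of Hunziker, Sigal and Soffer [HSS, Theorem 1.1].

> Let $H,\Lambda$ be self-adjoint, with $\operatorname{ad}^N_\Lambda g(H)$ bounded for all $N$ and all $g\in C_c^\infty(\mathbb R)$. Suppose $1_I(H)i[H,\Lambda]1_I(H)\ge\theta1_I(H)$ for an open interval $I$, and let $0<\vartheta<\theta$. Then for $g\in C_c^\infty(I)$ and every $N$,
> $$\|1(\Lambda<a+\vartheta t)\,e^{-itH}g(H)\,1(\Lambda>a)\|\le Ct^{-N}\qquad(t>0,\ a\in\mathbb R).\tag{7}$$

The constant in (7) is uniform over $\mathcal H$. Indeed, the direct sum of any sequence in $\mathcal H$ satisfies the same hypotheses. By a partition of unity, (7) holds for all $g\in C_c^\infty((\frac1{10},10))$, with $\vartheta=\frac1{20}$.

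Now fix $k$, and set $s_1=k+n$ and $s_2=s_1+k+4$. For $j\in\mathbb Z$ let $\Pi_j=1_{[j,j+1)}(\Lambda)$, and define
$$\|f\|_\pm=\sup_j\frac{\|\Pi_jf\|}{\omega(\pm j)},\qquad \omega(j)=\begin{cases}\langle j\rangle^{s_1},&j\ge0,\\ \langle j\rangle^{-s_2},&j<0.\end{cases}$$
Then $\|f\|_\pm\lesssim\|\langle\Lambda\rangle^{s_2}f\|$. If $f$ vanishes outside $B_{r_0}$, then $\Lambda f=0$ and $\|f\|_\pm=\|f\|$.

The following is a uniform version of estimates in [IK, Je].

**Proposition 3.1.** For $l\le k$, $\operatorname{Re}\zeta\in[\frac14,4]$ and $0<\operatorname{Im}\zeta\le1$,
$$|((H-\zeta)^{-l-1}f,h)|\lesssim\|f\|_+\|h\|_- .$$

*Proof.* We first show that for every $N$,
$$\|\Pi_{j'}(H-\zeta)^{-l-1}\Pi_j\|\lesssim\begin{cases}\langle j'-j\rangle^{k+1},&j'\ge j,\\ \langle j'-j\rangle^{-N},&j'<j.\end{cases}\tag{8}$$
On operators of the form $\Pi_{j'}T\Pi_j$, the map $[\Lambda,\cdot]$ differs from multiplication by $j'-j$ by a map of norm at most $1$. Hence
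$$\|\Pi_{j'}T\Pi_j\|\lesssim\langle j'-j\rangle^{-N}\big(\|T\|+\|\operatorname{ad}_\Lambda^NT\|\big).\tag{9}$$

Take $g\in C_c^\infty((\frac1{10},10))$ equal to $1$ near $[\frac14,4]$. By (9), the operator $(1-g(H))(H-\zeta)^{-l-1}$ satisfies (8). The remaining part is
$$\frac{i^{l+1}}{l!}\int_0^\infty t^le^{it\zeta}e^{-itH}g(H)\,dt .$$
The norm $\|\Pi_{j'}e^{-itH}g(H)\Pi_j\|$ is bounded. By (7), it is $O(t^{-N})$ for every $N$ once $\vartheta t\ge j'-j+2$. This proves (8) for $j'\ge j-2$. For $j'<j-2$, take the geometric mean of this rapid decay in $t$ with the bound from (6) and (9).

It remains to sum (8) against $\omega(-j')\omega(j)$.

- If $j'\le0\le j$, the rapid decay in (8) suffices.
- If $j'>0$ and $j\ge0$, the sum over $j$ is $O(\langle j'\rangle^{s_1+k+2-s_2})$, which is summable. The case $j'\le0$, $j<0$ is symmetric.
- If $j'>0>j$, the summand is $O((\langle j\rangle\langle j'\rangle)^{k+1-s_2})$. ∎

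Since $r_0$ and $k$ are arbitrary, the limits
$$R_\pm(\lambda)=(H-\lambda^2\mp i0)^{-1}:L^2_{\rm comp}(\mathbb R^n)\to L^2_{\rm loc}(\mathbb R^n)$$
exist and are smooth in $\lambda\in J:=[\frac12,2]$. By scaling, the positive spectrum is absolutely continuous.

From now on $r_0=4$. For compactly supported $f,h$ and $l\le k$, Proposition 3.1 and its adjoint give
$$|(\partial_\lambda^lR_\pm f,h)|\lesssim\|f\|_\pm\|h\|_\mp .\tag{10}$$

## 4. The wave from a point source

In Sections 4–6, $\lambda\in J$. We write $\mathcal O(K)$ for a function of $\lambda$ whose $C^k(J)$ norm is $\lesssim K$. A *symbol of order $m$* is a function satisfying
$$|\partial_\lambda^l\partial_z^\beta a|\lesssim|z|^{m-|\beta|}\quad\text{for all }l,\beta,$$
uniformly in the parameters $x,y$.

We follow Hadamard's construction [Hö, §17.4]. Let $\Phi_j^\pm(z)$ be the radial convolution kernel of $j!(-\Delta-\lambda^2\mp i0)^{-j-1}$. The Fourier transform gives $(-\Delta-\lambda^2)\Phi_0^\pm=\delta$ and, for $j\ge1$,
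$$(-\Delta-\lambda^2)\Phi_j^\pm=j\Phi_{j-1}^\pm,\qquad-2\nabla\Phi_j^\pm=z\,\Phi^\pm_{j-1},\qquad\partial_\lambda\Phi^\pm_{j-1}=2\lambda\Phi^\pm_j .$$
We use the following standard properties of these Hankel functions.

- For $|z|\ge c>0$, $e^{\mp i\lambda|z|}\Phi_j^\pm$ is a symbol of order $j-\kappa$.
- For $|z|\le1$, $|\Phi_j^\pm|\lesssim|z|^{1-n}$. Moreover $\Phi_j^\pm\in C^m$ if $2j+2>n+m$.
- $\Phi_j^+-\Phi_j^-$ is smooth.

Let $|y|\ge3$ and
$$\Gamma_y=\{z:\ 0<|z|<5|y|,\ \angle(z,-y)>\tfrac1{20}\}.$$
This set is star-shaped about $y$. For $z\in\Gamma_y$ and $s\in[0,1]$, put $z_s=y+s(z-y)$. The angle condition gives
$$|z_s|\gtrsim(1-s)|y|+s|z|\gtrsim(1-s)|y|+|z|.$$
Therefore
$$\int_0^1|z_s|^{-1-b}\,ds\lesssim|y|^{-1}|z|^{-b}\qquad(b\ge1).\tag{11}$$

Let $\tau_s(z)$ be the parallel transport for $\nabla_A=\nabla+iA$ along the segment from $z_s$ to $z$. It is unitary. Define
$$u_0=\tau_0,\qquad u_j(z)=-\int_0^1s^{j-1}\tau_s(z)\,(Pu_{j-1})(z_s)\,ds .$$
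Then $u_0(y)=I$, $(z-y)\cdot\nabla_Au_0=0$, and $((z-y)\cdot\nabla_A+j)u_j=-Pu_{j-1}$. It follows that in $\Gamma_y$
$$(P-\lambda^2)\sum_{j\le N}u_j\Phi_j^\pm(\cdot-y)=\delta_yI+(Pu_N)\Phi_N^\pm(\cdot-y).\tag{12}$$

**Lemma 4.1.** On $\Gamma_y$ we have $|\partial_z^\beta u_j|\lesssim|y|^{-j}|z|^{-j-|\beta|}$.

*Proof.* The parallel transport solves a linear ODE in $s$ with the skew-Hermitian coefficient $-i(z-y)\cdot A(z_s)$. For $|\beta|\ge1$, (1) and (11) give
$$\int_0^1\big|\partial_z^\beta[(z-y)\cdot A(z_s)]\big|\,ds\lesssim|y|\int_0^1|z_s|^{-1-|\beta|}\,ds\lesssim|z|^{-|\beta|}.$$
Differentiate the ODE, and use Duhamel's formula and unitarity. By induction on $|\beta|$, we get $|\partial_z^\beta\tau_s|\lesssim|z|^{-|\beta|}$. This proves the case $j=0$.

If the claim holds for $j-1$, then $|\partial^\beta Pu_{j-1}(z)|\lesssim|y|^{1-j}|z|^{-1-j-|\beta|}$. Insert this in the definition of $u_j$ and use (11). ∎

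Let $\chi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $\theta\in\{\frac1{10},\frac12\}$ put
$$\psi(z)=\chi(|z|)\,\Big(1-\chi\Big(\frac{|z|}{2|y|}\Big)\Big)\,\chi\Big(\frac{\angle(z,-y)}\theta\Big).$$
Then $\psi\in C_c^\infty(\Gamma_y)$ is a symbol of order $0$, and $\psi=1$ near $y$. The support of $\nabla\psi$ is contained in
$$\{1\le|z|\le2\}\ \cup\ \{2|y|\le|z|\le4|y|\}\ \cup\ \{\theta\le\angle(z,-y)\le2\theta\}.\tag{13}$$
Since $2\theta<\pi/2$, on this support we have
$$|z-y|\approx|y|,\qquad\text{and}\qquad z\cdot\nabla_z|z-y|\gtrsim|z|\ \text{ if }|z|>2.\tag{14}$$

Fix $N$ large in terms of $k$ and $n$. Define $G_y^\pm$ and $F_y^\pm$ by
$$G_y^\pm=\psi\sum_{j\le N}u_j\Phi_j^\pm(\cdot-y),\qquad(P-\lambda^2)G_y^\pm=\delta_yI+F_y^\pm .\tag{15}$$
Both are supported in $\{1\le|z|\le4|y|\}$, and $G_y^+-G_y^-\in C_c^\infty(\Omega)$.

**Lemma 4.2.**

**(a)** $G_y^+(z)-G_y^-(z)=\sum_\pm e^{\pm i\lambda|z-y|}\,\mathcal O(\langle z-y\rangle^{-\kappa})$.

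**(b)** On $\{|z-y|\ge c|y|\}$, the function $|y|^\kappa e^{\mp i\lambda|z-y|}G_y^\pm$ is a symbol of order $0$. For all $z\neq y$,
$$G_y^\pm(z)=e^{\pm i\lambda|y|}\,\mathcal O\big(|z|^k(|z-y|^{-\kappa}+|z-y|^{1-n})\big).$$

**(c)** We have
$$F_y^\pm=|y|^{-\kappa}e^{\pm i\lambda|z-y|}a^\pm+r^\pm,$$
where $a^\pm$ is a symbol of order $-1$ supported in $\operatorname{supp}\nabla\psi$, and
$$\partial_z^\beta r^\pm=e^{\pm i\lambda|y|}\,\mathcal O(|y|^{-\kappa}|z|^{k-N})\qquad(|\beta|\le s_2).$$

**(d)** $\|\partial_\lambda^l(e^{\mp i\lambda|y|}F_y^\pm)\|_\pm\lesssim|y|^{-\kappa}$ for $l\le k$.

*Proof.* Put $\phi(z)=|z-y|-|y|$. On $\operatorname{supp}\psi$ we have $|z|\ge1$, $\langle z-y\rangle\lesssim|y|$ and $|\phi|\le|z|$. In particular, $e^{\pm i\lambda\phi}=\mathcal O(|z|^k)$. By (12),
$$F_y^\pm=[P,\psi]\sum_{j\le N} u_j\Phi_j^\pm+r^\pm,\qquad r^\pm=\psi\,(Pu_N)\Phi_N^\pm.$$
The factor $|y|^{-j}$ in Lemma 4.1 cancels the extra growth $\langle z-y\rangle^j$ of $\Phi_j^\pm$. So (a)–(c) follow from that lemma, (14), and the listed properties of $\Phi_j^\pm$.

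We prove (d) for the sign $+$; the other sign is symmetric. For large $N$, the term $r^+$ is handled by (c) and the bound $\|f\|_+\lesssim\|\langle\Lambda\rangle^{s_2}f\|$.

After removing the factor $|y|^{-\kappa}$, the other term in $\partial_\lambda^l(e^{-i\lambda|y|}F_y^+)$ is a dyadic sum $\sum_Re^{i\lambda\phi}b_R$. Here $b_R$ is a symbol of order $k$ supported in $\operatorname{supp}\nabla\psi\cap\{R/2\le|z|\le2R\}$. The terms with $R<16$ are handled in the same way as $r^+$.

Let $R\ge16$, so that $X=z$ on the support. If $j\le cR$ with $c$ small, (14) gives
$$q:=\lambda z\cdot\nabla\phi-j\gtrsim R+|j|,$$
and $(R+|j|)/q$ is a symbol of order $0$ there. We have
$$e^{i\lambda\phi}b_R=(\Lambda-j)\big(e^{i\lambda\phi}b_R/q\big)-e^{i\lambda\phi}\Lambda(b_R/q),\qquad\|\Pi_j(\Lambda-j)\|\le1 .$$
Iterating this identity gives, for every $N'$,
$$\|\Pi_j(e^{i\lambda\phi}b_R)\|\lesssim R^{k+n/2}(R+|j|)^{-N'}\qquad(j\le cR).$$
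For $j>cR$ use the trivial bound $R^{k+n/2}$. The sum over $R$ is $O(\omega(j))$, which proves (d). ∎

## 5. The Fresnel integral

**Lemma 5.1.** Let $3\le L=|x|\le|y|$, $x\ne y$, and $S(z)=|z-x|+|z-y|$. Let $b$ be a symbol of order $-1$. Suppose that every $z$ in its support satisfies
$$1\le|z|\le4L,\qquad|z-x|\ge cL,\qquad|z-y|\ge c|y|,$$
and that $\operatorname{dist}(z,\mathbb Ry)\ge c|z|$ there whenever $2<|z|<L$. Then
$$\int e^{i\lambda S}b\,dz=e^{i\lambda|x-y|}\mathcal O(L^\kappa)+e^{i\lambda(|x|+|y|)}\mathcal O(L^\kappa).$$

*Proof.* Split $b=\sum b_R$ dyadically, with $|z|\approx R$ on $\operatorname{supp}b_R$. Let $I_R$ be the corresponding integrals. Put
$$\varrho=\min(R,\sqrt L),\qquad v=\varrho\nabla S.$$
On the support, $|\partial^\beta S|\lesssim L^{1-|\beta|}$ for $|\beta|\ge2$. Hence $(\varrho\partial)^\beta v$ is bounded for $|\beta|\ge1$.

The operator $\langle v\rangle^{-2}(1-i\lambda^{-1}\varrho\,v\cdot\nabla)$ fixes $e^{i\lambda S}$. Integrating by parts $m$ times, with $m$ as large as we please, gives
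$$I_R=\int e^{i\lambda S}\,\tilde b_R\,dz,\qquad|\partial_\lambda^l\tilde b_R|\lesssim R^{-1}\langle v\rangle^{-m},\qquad\operatorname{supp}\tilde b_R\subset\operatorname{supp}b_R .\tag{16}$$
Let $\delta=|\nabla S(0)|=\big|\frac x{|x|}+\frac y{|y|}\big|$. Comparing unit vectors gives
$$|\nabla S(z)-\nabla S(0)|\le4|z|/L .\tag{17}$$

*Scales $R\le\sqrt L$.* By (17),
$$|S(z)-S(0)|\lesssim R\delta+1\lesssim\langle v\rangle.$$
So (16) gives $I_R=e^{i\lambda S(0)}\mathcal O(R^{n-1})$. These terms sum to $e^{i\lambda(|x|+|y|)}\mathcal O(L^\kappa)$.

*Scales $R>\sqrt L$.* The identity
$$S^2-|x-y|^2=|z-x|\,|z-y|\,|\nabla S|^2$$
shows that $0\le S-|x-y|\lesssim L|\nabla S|^2=|v|^2$. Thus, for every $m$,
$$I_R=e^{i\lambda|x-y|}\mathcal O(K_R),\qquad K_R=R^{-1}\int_{\operatorname{supp}b_R}\langle\sqrt L\,\nabla S\rangle^{-m}\,dz .$$

Let $\ell$ be the line through $x$ and $y$. The component of $\nabla S$ orthogonal to $\ell$ has length
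$$\operatorname{dist}(z,\ell)\,\big(|z-x|^{-1}+|z-y|^{-1}\big)\gtrsim\operatorname{dist}(z,\ell)/L .$$
Integrating first across $\ell$ and then along it gives $K_R\lesssim L^\kappa$ for each $R$.

We use this bound only for the boundedly many scales with $R\approx1$, $R\approx L$ or $R\approx\delta L$. We claim that $|\nabla S|\gtrsim R/L$ on the support at every other scale.

If $|z|\le\delta L/8$, the claim follows from (17). Suppose instead that $|z|\ge2\delta L/c$ and $2<|z|<L$. Let $\pi$ be the orthogonal projection onto $y^\perp$. Then $|\pi x|\le\delta L$ and $|\pi z|\ge c|z|$, so
$$|\pi\nabla S|=\Big|\frac{\pi z-\pi x}{|z-x|}+\frac{\pi z}{|z-y|}\Big|\ge\frac{|\pi z|-|\pi x|}{|z-x|}\gtrsim\frac{|z|}L .$$
This proves the claim. At these scales $K_R\lesssim R^{n-1}(R/\sqrt L)^{-m}$, and the sum over $R>\sqrt L$ is $O(L^\kappa)$. ∎

## 6. Proof of Theorem 2

By Stone's formula, the spectral density of $\sqrt H$ is $E'(\lambda)=\frac\lambda{\pi i}(R_+-R_-)$. For $f\in L^2_{\rm comp}$, the function $E'(\lambda)f$ solves $(P-\lambda^2)v=0$ in $\Omega$. It is therefore smooth there, and depends continuously on $\lambda$.

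Put $k_y=\sum_j\lambda^{2j}k_{y,j}$. Apply Lemma 2.1 to $\varphi(\sqrt H)f$ for arbitrary test functions $\varphi$. This gives $(E'f)(y)=\int k_y^*E'f$. Since $E'$ is symmetric, its kernel satisfies
$$e(\lambda;\cdot,y)=E'k_y,\qquad e(\lambda;x,y)=\int k_x^*E'k_y=e(\lambda;y,x)^*.\tag{18}$$

Let $|y|\ge3$. Testing (15) against $E'f$ gives $(E'f)(y)=-\int(F_y^+)^*E'f$. Hence $e(\lambda;\cdot,y)=-E'F_y^+$. Since $G_y^+-G_y^-\in C_c^\infty(\Omega)$, we also have $R_-(F_y^+-F_y^-)=G_y^+-G_y^-$. Combining these,
$$\frac{\pi i}\lambda\,e(\lambda;\cdot,y)=(G_y^+-G_y^-)-R_+F_y^++R_-F_y^- .\tag{19}$$

We claim that on $J$
$$e(\lambda;x,y)=\sum_{\rho\in\{|x-y|,\,|x|+|y|\}}\sum_\pm e^{\pm i\lambda\rho}\,\mathcal O\big(w(x)w(y)\langle\rho\rangle^{-\kappa}\big).\tag{20}$$
By symmetry we may assume $|x|\le|y|$.

**Case 1: $|y|<3$.** Lemma 2.1, (10) and (18) give $e=\mathcal O(w(x)w(y))$.

**Case 2: $|x|<3\le|y|$.** Pair (19) with $k_x$. By Lemma 4.2(a),(d) and (10), the result is $\sum_\pm e^{\pm i\lambda|y|}\mathcal O(w(x)|y|^{-\kappa})$. This has the form (20).

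**Case 3: $3\le|x|\le|y|$.** The first term of (19) is covered by Lemma 4.2(a). The other two are alike, so we treat $R_+F_y^+$.

Choose $\theta\in\{\frac1{10},\frac12\}$ in the definition of $G_y^\pm$ so that $\angle(x,-y)$ has distance at least $\frac3{20}$ from $[\theta,2\theta]$. Then $|z-x|\gtrsim|x|$ on the set (13). For $G_x^\pm$, either value of $\theta$ will do.

The function $v=R_+F_y^+$ solves $(P-\lambda^2)v=F_y^+$ in $\Omega$ and is $C^2$ there. Testing the equation for $G_x^-$ against $v$ gives
$$(R_+F_y^+)(x)=\int(G_x^-)^*F_y^+-\int(F_x^-)^*R_+F_y^+ .$$
By Lemma 4.2(d), (10) and the Leibniz rule, the last integral is
$$e^{i\lambda(|x|+|y|)}\,\mathcal O(|x|^{-\kappa}|y|^{-\kappa}).$$

In the first integral, split $F_y^+$ as in Lemma 4.2(c). By Lemma 4.2(b), the term $r^+$ contributes $e^{i\lambda(|x|+|y|)}\mathcal O(|y|^{-\kappa})$. What remains is
$$|x|^{-\kappa}|y|^{-\kappa}\int e^{i\lambda S}b\,dz,$$
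where $b$ satisfies the hypotheses of Lemma 5.1, by (13), (14) and Lemma 4.2(b). This equals
$$e^{i\lambda|x-y|}\mathcal O(|y|^{-\kappa})+e^{i\lambda(|x|+|y|)}\mathcal O(|y|^{-\kappa}).$$
Both values of $\rho$ are at most $2|y|$, so (20) is proved.

Finally, $e_H(\mu\lambda;x,y)=\mu^{n-1}e_{H_\mu}(\lambda;\mu x,\mu y)$, and (20) is uniform over $\mathcal H$. A dyadic partition of unity in the frequency completes the proof. ∎

## 7. Proof of Theorem 3 and the Corollary

Let $\Theta(\lambda)$ be $\lambda^2$, $\lambda$ or $\langle\lambda\rangle$. Put
$$T=|t|\mu\Theta'(\mu),\qquad T'=|t|\mu^2\Theta''(\mu)\lesssim T.$$
By Theorem 2, the kernel of $e^{-it\Theta(\sqrt H)}\varphi(\sqrt H/\mu)$ is a sum of the integrals
$$\mu^n\int e^{-it\Theta(\mu s)\pm is\mu\rho}\,\varphi(s)s^{n-1}a_{\rho,\pm}(\mu s)\,ds .$$
On $J$, the first derivative of $t\Theta(\mu s)$ in $s$ has size $T$. The second has size $T'$, and the higher ones are $O(T)$.

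If $\mu\rho\notin[T/C,CT]$, integrate by parts $k$ times. Otherwise use van der Corput's lemma. Each integral is then bounded by
$$C\mu^nw(\mu x)w(\mu y)\times\begin{cases}(1+T)^{-k},&\mu\rho\notin[T/C,CT],\\(1+T)^{-\kappa}(1+T')^{-1/2},&\mu\rho\in[T/C,CT].\end{cases}\tag{21}$$
We take $k>n/2$.

**Proof of (ii).** This is immediate from (21). For the Klein–Gordon equation, $T=|t|\mu^2\langle\mu\rangle^{-1}$ and $T'=|t|\mu^2\langle\mu\rangle^{-3}$.

**Proof of (i).** Here $T=T'=2\mu^2|t|$. We sum (21) over dyadic $\mu$.

For $\mu\le|t|^{-1/2}$, use $w(\mu x)\le(\mu\sqrt{|t|})^{-\sigma}w(x/\sqrt{|t|})$ and $2\sigma<n$. This gives a geometric series with the required sum.

For $\mu>|t|^{-1/2}$, use $w(\mu x)\le w(x/\sqrt{|t|})$. Apart from the weights, the first alternative in (21) sums to $O(|t|^{-n/2})$. The second occurs only for the boundedly many $\mu\approx\rho/|t|$, and each contributes $O(|t|^{-n/2})$.

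The partial sums converge strongly to $e^{-itH}E_+$, so (i) follows.

**Proof of (iii).** Let $u_\mu=e^{-it\Theta(\sqrt H)}\varphi(\sqrt H/\mu)f$ and $w_\mu=w(\mu\,\cdot)$. The maps $f\mapsto u_\mu(t)/w_\mu$ are bounded from $L^2$ to $L^2(w_\mu^2dx)$. By (21), they satisfy the free $L^1\to L^\infty$ decay estimates on this measure space.

The Keel–Tao theorem [KT, Theorem 1.2] therefore bounds $u_\mu/w_\mu$ in $L^p_tL^q(w_\mu^2dx)$, with the free dependence on $\mu$. The same holds for $(\mu^{-2}H)^ju_\mu$.

This controls $u_\mu$ on $|x|\ge1/\mu$, where $w_\mu=1$. For the remaining ball, rescale space so that $\mu=1$. Since $\sigma q<n$, we have $w\in L^q(B_4)$. So (2) and Hölder's inequality give
$$\|u\|_{L^q(B_1)}\lesssim\sum_{j\le m}\|H^ju\|_{L^2(B_4)}\lesssim\sum_{j\le m}\|w^{-1}H^ju\|_{L^q(w^2dx)} .$$
This proves (iii) for each dyadic piece.

The function $e^{it\Theta(0)}u_\mu$ has time frequencies of size $\Theta(\mu)-\Theta(0)$. These numbers form a lacunary sequence. The Littlewood–Paley inequality in $t$ for $L^q$-valued functions, followed by Minkowski's inequality, gives
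$$\Big\|\sum_\mu u_\mu\Big\|_{L^pL^q}^2\lesssim\sum_\mu\|u_\mu\|_{L^pL^q}^2\qquad(2\le p,q<\infty).$$
The spectral theorem finishes the proof. ∎

**Proof of the Corollary.** The heat bound gives $\|e^{-tH}\|_{2\to\infty}\lesssim t^{-n/4}$, and hence $(B_0)$. Letting $\lambda\to0$ in any $(B_\sigma)$ shows that $\ker H=0$. So $E_+=I$, and Theorem 3(i) applies.

Conversely, let $f,h\in L^1\cap L^2$. The function $z^{n/2}(e^{-zH}f,h)$ is holomorphic in $\operatorname{Re}z>0$, continuous up to the boundary, and polynomially bounded. On the imaginary axis it is $O(\|f\|_1\|h\|_1)$. The Phragmén–Lindelöf principle gives the same bound for $z>0$. ∎

## 8. The Bernstein inequality: proofs of Theorems 1 and 4

By Theorem 3(i), Theorem 1 follows once $(B_0)$ is verified in each case.

### Case (a), and attractive potentials

Suppose $V\ge-U$, where $U$ is smooth and scalar and $-\Delta-U$ is bounded below. The Friedrichs extensions satisfy the diamagnetic inequality
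$$|e^{-tH}f|\le e^{t(\Delta+U)}|f|.\tag{22}$$
For Dirichlet problems on annuli, this follows from Kato's inequality and the maximum principle, also for Hermitian matrix coefficients. Exhausting $\Omega$ by annuli and using monotone convergence of forms gives (22).

If $V\ge0$, take $U=0$. For $u\in\operatorname{Ran}1_{[0,\lambda^2]}(H)$, write $u=e^{-tH}(e^{tH}u)$ with $t=\lambda^{-2}$. This gives $(B_0)$.

Now let $U=a|x|^{-2}$ with $0\le a<\frac{(n-2)^2}4$. By [LS, MS], the heat kernel of $-\Delta-U$ satisfies
$$p_t(x,x)\lesssim t^{-n/2}w(x/\sqrt t)^2,\qquad\sigma=\tfrac{n-2}2-\sqrt{\tfrac{(n-2)^2}4-a}.$$
The same argument gives $(B_\sigma)$.

### Case (b)

Take $U=C\langle x\rangle^{-2-\varepsilon}$, where we may assume $\varepsilon<1$. Put
$$m_\lambda=\|1_{[-\lambda^2,\lambda^2]}(H)\|_{2\to\infty}.$$
By (22), $m_\lambda$ is finite, and $m_\lambda\lesssim\lambda^{n/2}$ for $\lambda$ bounded away from $0$. Also by (22), the operator $Q_\lambda=(H+U+\lambda^2)^{-1}$ is dominated by $(-\Delta+\lambda^2)^{-1}$.

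We claim that for all small $\lambda$
$$\|u\|_\infty\lesssim\|u-Q_\lambda Uu\|_\infty\qquad(u\in L^2\cap L^\infty).\tag{23}$$
Otherwise there are $\lambda_j\to0$ and $u_j$ with $\|u_j\|_\infty=1$ such that $v_j=Q_{\lambda_j}Uu_j$ satisfies $\|u_j-v_j\|_\infty\to0$. We have
$$|v_j|\le(-\Delta)^{-1}U\lesssim\langle x\rangle^{-\varepsilon},\qquad(P+U+\lambda_j^2)v_j=Uu_j.$$
By elliptic regularity, a subsequence of $v_j$ converges uniformly. Its limit is a nonzero solution of $Pv=0$ tending to $0$ at infinity. This is excluded, so (23) holds.

Let $u$ be a unit vector in $\operatorname{Ran}1_{[-\lambda^2,\lambda^2]}(H)$, and put $f=(H+\lambda^2)u$. Then
$$u-Q_\lambda Uu=Q_\lambda f,\qquad\|f\|\le2\lambda^2,\qquad\|f\|_\infty\le2\lambda^2m_\lambda.$$
The kernel of $(-\Delta+\lambda^2)^{-1}$ has $L^1$ norm $O(\delta^2\lambda^{-2})$ on $B_{\delta/\lambda}$. Outside this ball it has $L^2$ norm $O_\delta(\lambda^{n/2-2})$. So (23) gives
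$$m_\lambda\le C\delta^2m_\lambda+C_\delta\lambda^{n/2}.$$
Choosing $\delta$ small proves $(B_0)$.

### Case (c)

By homogeneity it suffices to consider $\lambda=1$ and $|x|\le1$. Let $(\mu_j,Y_j)$ be the eigenvalues and normalized eigenfunctions of the angular operator. Put $\nu_j=(\mu_j+\frac{(n-2)^2}4)^{1/2}$, so that $\nu_j\ge\frac{n-2}2$.

Separation of variables bounds the kernel of $1_{[0,1]}(H)$ at $(x,x)$ by
$$|x|^{2-n}\sum_j|Y_j(x/|x|)|^2\int_0^1J_{\nu_j}(s|x|)^2\,s\,ds .$$
We have $|J_\nu(r)|\le(r/2)^\nu/\Gamma(\nu+1)$. The norms $\|Y_j\|_\infty$ and the eigenvalue counting function grow polynomially. So the expression is bounded for $|x|\le1$. This proves $(B_0)$ and completes the proof of Theorem 1. ∎

### Proof of Theorem 4

The operator $H=\mathcal D^2$ is a self-adjoint extension of an operator $P$ satisfying (1), with $A_j=\frac12(\alpha_jW+W\alpha_j)$. We show that $(B_\sigma)$ holds for $\sigma_*<\sigma\le1$. The hypotheses on $W$ and the choice of extension are dilation invariant, so we may take $\lambda=1$.

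**Step 1: a weighted inequality.** Let $u$ be smooth in $\Omega$, with bounded support and $|x|^{-1/2}u\in L^2$. Put $f=(-i\alpha\cdot\nabla+W)u$. We claim that
$$\big\||x|^{-\frac12-\gamma}u\big\|\lesssim\big\||x|^{\frac12-\gamma}f\big\|\qquad(0\le\gamma<1-\sigma_*).\tag{24}$$

In polar coordinates $x=r\hat x$,
$$\alpha\cdot\nabla=(\alpha\cdot\hat x)\Big(\partial_r+\frac{1-K}r\Big).$$
The spin–orbit operator $K$ is self-adjoint on $L^2(S^2;\mathbb C^4)$. It has spectrum $\mathbb Z\setminus\{0\}$ and anticommutes with $\alpha\cdot\hat x$. In the variable $s=\log r$, the function $v=ru$ satisfies
$$v'=(K+Q)v+g,\qquad Q=-i(\alpha\cdot\hat x)\,rW,\qquad g=i(\alpha\cdot\hat x)\,r^2f .$$
Here $\|Q\|\le\nu$ and $\int\|v\|^2ds<\infty$.

Let $h(s)=e^{-2\gamma\max(s,-T)}$. Then
$$\frac d{ds}\big[h\,(\operatorname{sgn}(K)v,v)\big]\ge2h\big[(1-\nu-\gamma)\|v\|^2-\|g\|\|v\|\big].$$
Integrate over $\mathbb R$, use Cauchy–Schwarz, and let $T\to\infty$. This proves (24) for $\gamma<1-\nu$.

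In the Coulomb case, $K+Q$ is independent of $s$. It is a direct sum of the blocks
$$\begin{pmatrix}j&\mp i\nu\\ \mp i\nu&-j\end{pmatrix},\qquad j\ge1.$$
These have eigenvalues $\pm\sqrt{j^2-\nu^2}$, and are diagonalized by matrices with uniformly bounded condition numbers. After this change of basis, the same argument proves (24) for $\gamma<\sqrt{1-\nu^2}$.

**Step 2: the pointwise bound.** Let $u\in\operatorname{Ran}1_{[-1,1]}(\mathcal D)$. Each $\mathcal D^ju$ lies in $H^{1/2}\subset L^2(|x|^{-1}dx)$, so (24) applies to its cutoffs.

Taking $\gamma=0$ gives $\||x|^{-1/2}\mathcal D^ju\|\lesssim\|u\|$ for all $j$. Since $\frac12-\gamma>-\frac12$, a second application gives
$$\big\||x|^{-1/2-\gamma}H^ju\big\|\lesssim\|u\|.$$
For $|x|\le1$, the rescaled interior elliptic estimate on $B=B(x,|x|/2)$ now yields
$$|u(x)|\lesssim|x|^{-3/2}\big(\|u\|_{L^2(B)}+|x|^2\|Hu\|_{L^2(B)}\big)\lesssim|x|^{\gamma-1}\|u\| .$$
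This is $(B_\sigma)$ with $\sigma=1-\gamma$.

**Step 3: conclusion.** Choose $\sigma\in(\sigma_*,1]$ with $\sigma q<3$. Since $\ker\mathcal D=0$,
$$e^{-it\mathcal D}=e^{-it\sqrt H}1_{(0,\infty)}(\mathcal D)+e^{it\sqrt H}1_{(-\infty,0)}(\mathcal D).$$
The first assertion follows from Theorem 3(iii).

If $W$ anticommutes with $\alpha_0$, uniqueness of the extension gives $\alpha_0\mathcal D\alpha_0=-\mathcal D$. Hence $(\mathcal D+\alpha_0)^2=H+1$, and the second assertion follows in the same way. ∎
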